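\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\segment}[2]{\subsection{#2}\label{#1}}
\theoremstyle{definition}
\newtheorem*{thm*}{Theorem}
\newtheorem{sthm}[subsection]{Theorem}
\newtheorem{sprop}[subsection]{Proposition}
\newtheorem{slm}[subsection]{Lemma}
\newtheorem{scor}[subsection]{Corollary}
\newtheorem{ssthm}[subsubsection]{Theorem}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Hh}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\Ga}{\Gamma}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\eff}{\mathrm{eff}}
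\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Free}{\operatorname{Free}}
\newcommand{\CE}{\operatorname{CE}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spc}{\operatorname{Spc}}
\newcommand{\Lb}{L_{\mathrm{bir}}}
\newcommand{\Ct}{\widetilde C}
\newcommand{\Dh}{\widehat\Delta}

\title{Lie models for rational motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Lie algebra models for unstable motivic homotopy theory with rational coefficients, over any field of characteristic zero containing $\sqrt{-1}$. We consider the pointed connected rational motivic spaces which become contractible when dense open immersions are inverted. These turn out to be the same as connective Lie algebras in Voevodsky's $1$-effective motives. In contrast with Quillen's theorem in topology, no condition on the fundamental group is needed, and every smooth $\Af^1$-connected variety has a model.

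As an application, we express all the rational $\Af^1$-homotopy sheaves of a wedge of projective lines, and of a smooth projective rational surface over an algebraically closed field, in terms of motivic cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\segment{overview}{Overview}
Quillen \cite{Qu} attaches to a simply connected space a differential graded Lie algebra which determines its rational homotopy type. The homology of the Lie algebra is the rational homotopy of the space, and its Chevalley--Eilenberg complex is the coalgebra of rational chains. In the homotopy theory of Morel and Voevodsky \cite{MV}, the part of the chain complex is played by the motive. This raises the problem of describing rational motivic spaces by Lie algebras in Voevodsky's category $\DM^\eff(k,\QQ)$.

A solution under Quillen's hypothesis would say little about varieties. A smooth proper $\Af^1$-connected variety of positive dimension is never $\Af^1$-simply connected \cite{AM}, and the $\Af^1$-fundamental group of a complex cubic surface is not even nilpotent (segment \ref{nonnil}). We solve the problem under a hypothesis of a different kind. Call a motivic space \emph{birational} if it takes dense open immersions to equivalences, and let $\Lb$ be the localization onto such spaces. We say that $X$ has \emph{positive weight} if $\Lb X$ is contractible. Every smooth $\Af^1$-connected variety has positive weight (proposition \ref{pw}).

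Here is a sample of what the resulting theory computes. We write $\pi_i$ for the $\Af^1$-homotopy sheaves and $\Hh^j(\QQ(n))$ for the sheaves of motivic cohomology.

\begin{thm*}[\ref{surf} below]
Let $X$ be a smooth projective rational surface of Picard number $r\ge2$ over an algebraically closed field of characteristic zero.\footnote{The remaining surface is $\PP^2=(\Af^3\setminus0)/\Gm$, whose rational homotopy can be read off from \cite{AFH}.} Define integers $\ell_n$ by
\[
\prod_{n\text{ odd}}(1+t^n)^{\ell_n}\prod_{n\text{ even}}(1-t^n)^{-\ell_n}=\frac1{1-rt+t^2}.
\]
Then for all $i\ge1$,
\[
\pi_i(X)\otimes\QQ\;\cong\;\bigoplus_{n\ge1}\Hh^{n+1-i}(\QQ(n))^{\oplus\ell_n}.
\]
For $i=1$, the left side means the Lie algebra of the Malcev completion.
\end{thm*}

\noindent
For a cubic surface the multiplicities begin $7,27,105$.

\segment{earlier}{Relation to earlier work}
The problem of finding algebraic models for rational motivic spaces is taken up by Guzman \cite{Gu}. For an algebraically closed field of coefficients, she embeds the homology localization of the motivic homotopy category into presheaves of simplicial coalgebras. She leaves models with transfers for future work. Iwanari \cite{Iw} studies the cohomological motive of a variety as a commutative algebra, in analogy with Sullivan's forms.

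The results closest to ours are those of Asok--Fasel--Hopkins \cite{AFH}. They construct a rationalization of motivic spaces which has the expected effect on homotopy sheaves under a (stalkwise) nilpotence hypothesis. Over fields which are not formally real, they determine it for the split affine quadrics and for $SL_n$. We borrow from them the plan of rationalizing one smooth scheme at a time. What we add is an algebraic description of a whole homotopy theory, and the removal of the nilpotence hypothesis.

\segment{intromain}{Relation to mixed motives, main theorem}
Let $\Spc^+$ denote the $\infty$-category of pointed connected motivic spaces of positive weight. Call a pointed connected motivic space \emph{rational} if its homotopy sheaves are uniquely divisible. Inside $\DM^\eff(k,\QQ)$, take the localizing subcategory generated by the twists $M(U)(1)$ of motives of smooth schemes. Let $\DM^+$ consist of those of its objects which are connective for the homotopy $t$-structure.

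\begin{ssthm}[Lie models]\label{main}
Let $k$ be a field of characteristic zero containing $\sqrt{-1}$. There is an adjunction
\[
\la:\Spc^+\rightleftarrows\Lie(\DM^+):B
\]
with the following properties.
\begin{enumerate}
\item The functor $B$ is fully faithful, and its essential image consists of the rational objects of $\Spc^+$.
\item For $X\in\Spc^+$, the groups of sections of $\pi_1X$ are locally nilpotent, and $H_0(\la X)$ is the Lie algebra of the Malcev completion of $\pi_1X$. For $i\ge2$ we have $H_{i-1}(\la X)\cong\pi_i(X)\otimes\QQ$.
\item There is a natural equivalence $M(X)\simeq\CE_*(\la X)$ of cocommutative coalgebras in $\DM^\eff(k,\QQ)$.
\end{enumerate}
\end{ssthm}

\segment{introind}{Ind-nilpotent spaces}
We deduce theorem \ref{main} from a statement in which neither weights nor transfers appear. A space is \emph{ind-nilpotent} if its Postnikov truncations are filtered colimits of nilpotent spaces. There is a similar notion for Lie algebras, and both extend to sheaves.

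\begin{thm*}[\ref{indthm} below]
Rational ind-nilpotent motivic spaces are equivalent to ind-nilpotent connective Lie algebras in Morel's $\Af^1$-derived category with $\QQ$-coefficients.
\end{thm*}

\noindent
For sheaves of spaces, the corresponding statement follows from classical rational homotopy theory. The difficulty is to see that it respects $\Af^1$-invariance. This comes down to comparing a sheaf of Lie algebras $\fg$ with the sheaf of groups $\exp\fg$. When $\fg$ is nilpotent one can climb a central series, but here there is no such series. We use instead a criterion for strong $\Af^1$-invariance in which the group law enters only through torsors on the affine line over a field. A sheaf of groups may be far from nilpotent, and yet its \emph{pointed} sections over an open subset of the line act nilpotently on every strictly invariant module. The source of this is the relation
\[
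[a][a]=[a][-1]
\]
in Milnor--Witt K-theory. The same relation shows that positive weight implies ind-nilpotence. Finally, we show that rational complexes of positive weight satisfy \'etale descent, so that they are motives.

\segment{limits}{The hypotheses}
Some condition on $k$ is needed. Over $\mathbb R$, the sheaf $\pi_1(\Af^2\setminus0)\otimes\QQ=K_2^{MW}\otimes\QQ$ does not satisfy Galois descent, so theorem \ref{main} is false. We do not treat the remaining non-real fields, nor positive characteristic. The condition on weights cannot simply be dropped either. If $E$ is an elliptic curve, then $K(\QQ[E],2)$ is a simply connected rational motivic space, and again its homotopy sheaf does not satisfy Galois descent.

\section{Nilpotence of sections}

\segment{conv}{}
From now on $k$ has characteristic zero and contains $\sqrt{-1}$. Sheaves are Nisnevich sheaves on smooth $k$-schemes. They are closed under filtered colimits of presheaves, and equivalences between them can be tested on henselian local rings. We evaluate presheaves on essentially smooth schemes by taking colimits, and all local rings and fields over $k$ are understood to be essentially smooth. A subscript $K$ denotes base change to such a field. Whatever we prove over $k$ holds over $K$ as well.

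For $\Lambda=\ZZ$ or $\QQ$, let $D(\Lambda)$ be the symmetric monoidal $\infty$-category of $\Af^1$-invariant sheaves of complexes of $\Lambda$-modules. We write $C(Y)$ and $\Ct(Y)$ for the chains and reduced chains of a motivic space, and $H_i$ for homology sheaves. Put $T=\Ct(\Gm)$, and let $D(\Lambda)(1)$ be the localizing subcategory generated by the objects $T\otimes C(U)$ with $U$ smooth. By homotopy purity, its right orthogonal consists of the birational objects, that is, those which invert dense open immersions.

\segment{morel}{Theorems of Morel}
A sheaf of groups $G$ is \emph{strongly invariant} if its classifying sheaf is $\Af^1$-invariant. Looking at stalks, this means that
\[
\tag{*}
G(\Oo)=G(\Af^1_\Oo)\quad\text{and}\quad H^1(\Af^1_\Oo,G)=*
\]
for every henselian local $\Oo$. An abelian sheaf is \emph{strictly invariant} if all its cohomology is $\Af^1$-invariant. The contraction $G_{-1}(U)$ is the kernel of evaluation at $1$ on $G(U\times\Gm)$. We use the following results of \cite[Chapters 3 and 5--7]{Mo}.
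\begin{enumerate}
\item The sheaf $\pi_1$ of a pointed motivic space is strongly invariant. A pointed connected sheaf of spaces is motivic if and only if all its homotopy sheaves are strongly invariant. A strongly invariant abelian sheaf is strictly invariant.
\item A strongly invariant sheaf is \emph{unramified}: restriction to a dense open is injective, and is bijective if the complement has codimension at least $2$.
\item A sheaf of complexes lies in $D(\Lambda)$ if and only if its homology sheaves are strictly invariant. These sheaves form the heart of a $t$-structure, whose connective part contains the $C(Y)$ and is closed under $\otimes$.
\item Contraction preserves strong invariance and is exact on strictly invariant sheaves. A strictly invariant $M$ with $M_{-1}=0$ is birational.
\item We have $\pi_1(\Sigma\Gm^{\wedge2})=K_2^{MW}$, and the ring of endomorphisms of $T$ in $D(\ZZ)$ is $GW(k)$.
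\end{enumerate}

\segment{levine}{A theorem of Levine}
Let $\Dh^n_K$ be the semilocalization of the algebraic simplex $\Delta^n_K$ at its vertices. The zeroth slice of an $S^1$-spectrum $E$, evaluated at a field $K$, is the realization of $E(\Dh_K^\bullet)$; see \cite[Theorem 7.1.1]{Le1} and \cite[\S2]{KL}. In particular,
\[
\tag{*}
|E(\Dh^\bullet_K)|\simeq0\qquad\text{for }E\in D(\Lambda)(1).
\]
We also recall that strictly invariant sheaves have no higher cohomology on the semilocal schemes $\Dh^n_K$ \cite{CHK}.

\begin{slm}\label{diag}
Let $G$ be strongly invariant, and let $f\in G(U\times\Gm^n)$ be trivial wherever one of the $n$ coordinates equals $1$. If $n=2$ then $f(t,t)^2=1$. If $n=3$ then $f(t,t,t)=1$.
\end{slm}

\begin{proof}
Since $-1$ is a square, we have $[a^2]=2[a]$ in Milnor--Witt K-theory. Hence $2[-1]=0$ and $[-1]^2=2[\sqrt{-1}][-1]=0$. We also have $[t][t]=[t][-1]$.

For any smooth $W$, the sheaf $G(W\times-)$ is strongly invariant, being $\pi_1$ of a mapping space. So by \ref{morel}(5), as a function of any two of its coordinates, $f$ factors through a homomorphism out of $K_2^{MW}$. This gives the first claim. For the second,
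\[
f(t,t,t)=f(t,-1,t)=f(t,-1,-1)=1.\qedhere
\]
\end{proof}

\begin{scor}\label{gamma}
Let $G$ be strongly invariant, let $\Ga=G_{-1}$, and let $Z$ be the center of the sheaf $\Ga$. Then $\Ga/Z$ is abelian and killed by $2$, and both $Z$ and $\Ga/Z$ are strictly invariant.
\end{scor}

\begin{proof}
Apply lemma \ref{diag} to $[\phi(a),\psi(b)]$ and to $[[\phi(a),\psi(b)],\chi(c)]$, for sections $\phi,\psi,\chi$ of $\Ga$. We find that commutators in $\Ga$ are central of order at most $2$. Hence squares are central too.

The sheaf $Z$ is $\pi_1$ of the space of self-maps of the classifying sheaf of $\Ga$, based at the identity. So it is strictly invariant. For $\Oo$ henselian local, $H^1(\Af^1_\Oo,\Ga)$ and $H^{i}(\Af^1_\Oo,Z)$ for $i>0$ are trivial. The cohomology sequence of a central extension now gives \ref{morel}(*) for $\Ga/Z$.
\end{proof}

\segment{tnil}{}
Call a section $s$ of a strictly invariant sheaf $M$ \emph{$\otimes$-nilpotent} if the section $s^{\otimes n}$ of $H_0(M^{\otimes n})$ vanishes for some $n$. This property is preserved by morphisms of sheaves, and it may be checked at generic points. Given finitely many $\otimes$-nilpotent sections, every sufficiently long tensor word in them vanishes, because one letter occurs many times. In particular, their sum is $\otimes$-nilpotent.

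\begin{sprop}\label{smash}
If $E\in D(\ZZ)(1)$ is connective, then every section of $H_0E$ is $\otimes$-nilpotent.
\end{sprop}

\begin{proof}
It is enough to treat a section $s$ over a field $K$, which we take as base field. By segment \ref{levine}, we have $s=m(1)-m(0)$ for some open $V\subset\Af^1_K$ containing $0$ and $1$ and some $m\in H_0E(V)$. So it suffices to treat the universal such section, which is the morphism
\[
s_V=(1)-(0):\ZZ\to\Ct(V).
\]
By homotopy purity,
\[
\tag{*}
\Ct(V)\simeq\bigoplus_{x\notin V}\Ct(\Af^1\setminus x),\qquad\Ct(\Af^1\setminus x)\simeq T\otimes C(x).
\]
We may therefore assume $V=\Af^1\setminus x$, and argue by induction on the degree of $x$, over all fields at once.

If $x$ is rational, then $(V,0)\cong(\Gm,1)$, and $s_V^{\otimes3}=0$ by lemma \ref{diag}. Otherwise $x$ splits over $\ka(x)$ into points of smaller degree. By induction, some $s_V^{\otimes n}$ vanishes after base change to $\ka(x)$. By the projection formula, $\mathrm{id}_{C(x)}\otimes s_V^{\otimes n}=0$. Hence
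\[
s_V^{\otimes(n+1)}=(\mathrm{id}_{T\otimes C(x)}\otimes s_V^{\otimes n})\circ s_V=0.\qedhere
\]
\end{proof}

\segment{actdef}{}
A group $N$ acts \emph{nilpotently} on an abelian sheaf if, for some $n$, all the operators $(g_1-1)\cdots(g_n-1)$ with $g_i\in N$ vanish. If $V\subset\Af^1_K$ is an open containing $0$, we write $G(V,0)$ for the group of sections over $V$ which are trivial at $0$.

\begin{scor}\label{act}
Let a sheaf of groups $G$ act on a strictly invariant sheaf $M$.
\begin{enumerate}
\item The group $G(V,0)$ acts nilpotently on $M|_V$.
\item Suppose that every map from $G$ to a birational $\Af^1$-invariant sheaf of sets is constant. Then every finitely generated subgroup of $G(U)$ acts nilpotently on $M|_U$.
\end{enumerate}
\end{scor}

\begin{proof}
The sheaf of rings $R=\underline{\End}(M)$ is strictly invariant, since it is $H_0$ of an internal Hom in $D(\ZZ)$.

(1) For $g\in G(V,0)$, the pointed map $g-1:V\to R_K$ extends to a morphism $H_0\Ct(V)\to R_K$. So a product of $n$ such operators is an image of the $n$th tensor power of the tautological section of $H_0\Ct(V)$ over $V$. That section is $\otimes$-nilpotent by proposition \ref{smash} and \ref{smash}(*).

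(2) Let $I$ be the image of the evaluation map $H_0(T\otimes R_{-1})\to R$. Then $I_{-1}=R_{-1}$, so $R/I$ is birational. Hence $g-1$ lies in $I$ for every section $g$ of $G$. Over a field, sections of $I$ lift to $H_0(T\otimes R_{-1})$, so they are $\otimes$-nilpotent. Thus, for any $g_1,\dots,g_r\in G(U)$, the elements $g_i-1$ generate a nilpotent nonunital subring of $R(U)$. This subring contains $g-1$ for every $g$ in the group generated by the $g_i$.
\end{proof}

\section{Ind-nilpotent spaces}

\segment{inddef}{}
A pointed connected space is \emph{ind-nilpotent} if every finitely generated subgroup $N$ of $\pi_1$ is nilpotent, and each $\pi_i$ with $i\ge2$ is a union of nilpotent $N$-modules. A connective differential graded Lie algebra over $\QQ$ is \emph{ind-nilpotent} if the same holds for the finitely generated subalgebras of $H_0$ acting on the $H_i$. The proof of proposition \ref{classical} shows that this agrees with the description given in the introduction.

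For a pointed connected sheaf of spaces $X$, let $X^\circ(U)$ be the component of the base point in $X(U)$. For a connective sheaf of Lie algebras $L$, let $L^\circ(U)=\tau_{\ge0}L(U)$. We call $X$ or $L$ \emph{ind-nilpotent} if all the $X^\circ(U)$, respectively all the $L^\circ(U)$, are so.

\begin{sthm}\label{indthm}
There is an equivalence $B$ from ind-nilpotent connective Lie algebras in $D(\QQ)$ to rational ind-nilpotent motivic spaces. There are natural identifications
\[
\Om BL\simeq\Om^\infty L,\qquad\pi_1BL\cong\exp H_0L,\qquad C(BL)\simeq\CE_*(L)
\]
of pointed spaces, of groups, and of coalgebras in $D(\QQ)$ respectively.

Moreover, every ind-nilpotent motivic space $X$ has a universal map $X\to X_\QQ$ to a rational ind-nilpotent one. This map rationalizes the homotopy sheaves and is an equivalence on rational chains. The space $\Om X_\QQ$ is a filtered colimit of copies of $\Om X$.
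\end{sthm}

The proof takes up this section. Segments \ref{crit}--\ref{explog} deal with fundamental groups, and segments \ref{classical}--\ref{indproof} with spaces.

\segment{crit}{A criterion for strong invariance}
Consider the following conditions on a sheaf of groups $G$. They are modeled on Morel's axioms \cite[Chapter 2]{Mo}.
\begin{enumerate}
\item[(G1)] $G$ is unramified, and $G(U)=G(U\times\Af^1)$ for all $U$.
\item[(G2)] Let $Y$ be henselian local and let $D=\{\varpi=0\}$ be a smooth divisor. Then restriction to the graph of $\varpi$ is a surjection
\[
G(Y\times\Gm)\to G(Y\setminus D),\qquad g\mapsto g(\varpi).
\]
Moreover, $g(\varpi)\in G(Y)$ if and only if $g|_{D\times\Gm}\in G(D)$.
\item[(G3)] $H^1(\Af^1_K,G)=*$ for every field $K$.
\end{enumerate}
The point is that (G1) and (G2) involve only the underlying sheaf of sets, and are preserved by filtered colimits of sheaves of sets.

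Since $G(Y\times\Gm)=G_{-1}(Y)\rtimes G(Y)$, condition (G2) can be restated as follows. Every element of $G(Y\setminus D)$ has the form $\phi(\varpi)u$ with $\phi\in G_{-1}(Y)$ and $u\in G(Y)$, and $\phi(\varpi)$ lies in $G(Y)$ exactly when $\phi|_D=1$. As $Y$ retracts onto $D$, we obtain a \emph{residue} bijection
\[
\tag{*}
G(Y\setminus D)/G(Y)\cong G_{-1}(D),\qquad\phi(\varpi)\mapsto\phi|_D.
\]

\begin{slm}\label{critlem}
A sheaf of groups is strongly invariant if and only if it satisfies (G1)--(G3).
\end{slm}

\begin{proof}
Suppose $G$ is strongly invariant. Only (G2) needs proof. A retraction $\rho:Y\to D$, together with $\varpi$, identifies $Y$ with a henselization of $\Af^1_D$. An element $g\in G(Y\setminus D)$ glues the trivial torsors on $Y$ and on $D\times\Gm$ to a torsor on $\Af^1_D$, which must be trivial. Hence $g=(\rho^*\phi)(\varpi)u$ with $\phi\in G_{-1}(D)$ and $u\in G(Y)$. If $(\rho^*\phi)(\varpi)$ extends to $Y$, then $\phi$ extends to $\Af^1_D$, and so $\phi=1$.

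It remains to see that $\psi(\varpi)\in G(Y)$ whenever $\psi\in G_{-1}(Y)$ is trivial on $D$. The obstruction is the pointed map from $Y/(Y\setminus D)$ to the classifying sheaf of $G$ obtained by composing $\psi$ with
\[
(\mathrm{id},\varpi):Y/(Y\setminus D)\to Y_+\wedge(\Af^1/\Gm).
\]
Homotopy purity \cite[\S3, Theorem 2.23]{MV} is natural for transverse maps of smooth pairs. It identifies the displayed map with the inclusion of $D_+\wedge(\Af^1/\Gm)$. So the obstruction vanishes.

Conversely, assume (G1)--(G3). Let $\Oo$ be henselian local with fraction field $K$, and let $P$ be a right $G$-torsor on $\Af^1_\Oo$. Choose a trivialization $p_0$ along the zero section. By (G3), $P$ has a section $s$ over $\Af^1_K$, and we may normalize it so that $s(0)=p_0$. We claim that $s$ extends to $\Af^1_\Oo$. By (G1), it is enough to extend it over each vertical divisor. So we may assume that $\Oo$ is a henselian discrete valuation ring, with uniformizer $\varpi$ and residue field $\ka$.

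Near a point of $D=\Af^1_\ka$, choose a local section $p$ of $P$ and write $p=sg$ away from $D$. The residue of $g$ does not depend on $p$. These residues therefore glue to a section of $G_{-1}$ over $D$, which is constant by (G1). To evaluate it at the origin, choose $p$ there with $p(0)=p_0$, and write $g=\phi(\varpi)u$. Then $g$ is trivial along the zero section. By (G2) applied to $\Spec\Oo$, the section $\phi$ is trivial at the origin of $D$. Thus all the residues are trivial, and $s$ extends. This proves \ref{morel}(*).
\end{proof}

\begin{slm}\label{affine}
Let a locally nilpotent $\QQ$-Lie algebra $\fn$ act nilpotently on a vector space $A$, and let $d:\fn\to A$ be a $1$-cocycle. Let $\exp\fn$ act affinely on $A$ by
\[
\exp(\xi)\cdot a=e^\xi a+\frac{e^\xi-1}{\xi}\,d\xi.
\]
Then the following are equivalent:
\begin{enumerate}
\item $d$ is surjective;
\item the action is transitive;
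\item every $a\in A$ has a nonzero integer multiple in the orbit of $0$.
\end{enumerate}
\end{slm}

\begin{proof}
Consider the finite filtration $A_j=\fn^jA$. The operators $e^\xi$ and $(e^\xi-1)/\xi$ preserve it and are the identity on its graded pieces.

Assume (1). Given $a\in A_j$, choose $\xi$ with $d\xi=-a$. Then $\exp(\xi)\cdot a\in A_{j+1}$. Repeating this moves $a$ to $0$, which gives (2). Clearly (2) implies (3).

Assume (3). Given $a\in A_j$, write $ma=\exp(\xi)\cdot0$. Then $d\xi\in A_j$ and $d\xi\equiv ma$ modulo $A_{j+1}$. So (1) follows by descending induction on $j$.
\end{proof}

\segment{malcev}{}
The Malcev completion $N_\QQ$ of a locally nilpotent group is the colimit of the completions of its finitely generated subgroups. It is the exponential of a locally nilpotent Lie algebra, and it is an exact functor of $N$. As a set, it is the colimit of the power maps
\[
N\xrightarrow{\ 2\ }N\xrightarrow{\ 3\ }N\xrightarrow{\ 4\ }\cdots.
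\]
In particular, if $G$ is a sheaf whose groups of sections are locally nilpotent, then $U\mapsto G(U)_\QQ$ is again a sheaf $G_\QQ$.

\begin{sprop}\label{explog}
Let $G$ be a sheaf whose groups of sections are locally nilpotent, and write $G_\QQ=\exp\fg$.
\begin{enumerate}
\item If $G$ is strongly invariant, then $\fg$ is strictly invariant.
\item If $\fg$ is strictly invariant, then $G_\QQ$ is strongly invariant.
\end{enumerate}
\end{sprop}

\begin{proof}
The sheaves $\fg$ and $G_\QQ$ have the same underlying sheaf of sets, which is a filtered colimit of copies of $G$. So under either hypothesis, both satisfy (G1) and (G2).

Under either hypothesis, moreover, $\fg_{-1}$ is a strictly invariant sheaf of \emph{abelian} Lie algebras. In case (1) it is $Z\otimes\QQ$, by corollary \ref{gamma}. In case (2), apply lemma \ref{diag} to $[m(a),m'(b)]$ for sections $m,m'$ of $\fg_{-1}$.

We turn to (G3). Let $S$ be a finite set of closed points of $\Af^1_K$, with complement $V$. After a translation, $0\in V$. For $x\in S$, let $\Oo_x$ be the henselian local ring, $F_x$ its fraction field and $\varpi_x$ a uniformizer. For any sheaf of groups $H$, the torsors on $\Af^1_K$ which are trivial on $V$ are classified by
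\[
H(V)\Big\backslash\prod_{x\in S}H(F_x)/H(\Oo_x).
\]
Every torsor is trivial on some $V$. Also $H(V)=H(V,0)H(K)$, and $H(K)$ fixes the base point of the product. So $H$ satisfies (G3) if and only if $H(V,0)$ always acts transitively on the product.

Let $\fa_x\subset\fg(F_x)$ consist of the elements $m(\varpi_x)$ with $m\in\fg_{-1}(\Oo_x)$. By (G2), it is an abelian ideal, and $\fg(F_x)=\fa_x+\fg(\Oo_x)$. Hence
\[
G_\QQ(F_x)/G_\QQ(\Oo_x)=\fa_x/(\fa_x\cap\fg(\Oo_x))=\fg(F_x)/\fg(\Oo_x).
\]
Call this vector space $A_x$. The group $\exp\fa_x$ acts on it by translations, and $G_\QQ(\Oo_x)$ acts through the adjoint action. So the action of $G_\QQ(F_x)$ is given by the formula of lemma \ref{affine}, with $d$ the projection $\fg(F_x)\to A_x$.

Put $\fn=\fg(V,0)$ and $A=\bigoplus A_x$. By corollary \ref{act}(1), $\fn$ acts nilpotently on $\fg_{-1}(F_x)$. Evaluation at $\varpi_x$ is an equivariant map $\fg_{-1}(F_x)\to\fg(F_x)$ whose image contains $\fa_x$. So $\fn$ acts nilpotently on $A$, and lemma \ref{affine} applies.

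Condition (G3) for $\fg$ is condition (1) of that lemma, and (G3) for $G_\QQ$ is its condition (2). Finally, (G3) for $G$ implies its condition (3). Indeed, by \ref{crit}(*), the orbit of $0$ then contains the image of $\prod G_{-1}(\ka(x))$ in $A=\prod G_{-1}(\ka(x))_\QQ$. We conclude by lemma \ref{critlem} and \ref{morel}(1).
\end{proof}

\begin{sprop}\label{classical}
Theorem \ref{indthm} holds with ordinary spaces in place of motivic spaces, and differential graded Lie algebras over $\QQ$ in place of Lie algebras in $D(\QQ)$.
\end{sprop}

\begin{proof}
For nilpotent objects of finite type, this is classical rational homotopy theory \cite{Su,BG,Ne}. The space $B\fl$ is the Sullivan realization of $\CE^*(\fl)$. Its rational cochains are $\CE^*(\fl)$, and its fundamental group is $\exp H_0\fl$.\footnote{The equivalence is usually stated for homotopy categories. It holds on mapping spaces because $B$ takes central extensions to principal fibrations, and maps into abelian objects are computed on both sides by reduced Chevalley--Eilenberg cochains.} Since $\QQ$ is the free Lie algebra on one generator of degree $0$,
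\[
\Om B\fl=\Map_*(K(\QQ,1),B\fl)=\Map(\QQ,\fl)=\Om^\infty\fl.
\]

Now fix $n$, and restrict to spaces with $\pi_i=0$ for $i>n+1$ and to Lie algebras with $H_i=0$ for $i>n$. Call such a space \emph{small} if it is nilpotent with finitely generated homotopy groups. Call such a Lie algebra \emph{small} if it is nilpotent with finite dimensional homology. A small object has a cell structure with finitely many cells in each dimension. So it is compact among truncated objects, and its cohomology commutes with filtered colimits of coefficient modules.

We claim that a truncated ind-nilpotent space $Z$ is a filtered colimit of small ones. It suffices to show that any map to $Z$ from a finite pointed connected complex factors through a small space. For $n=0$, use the image on fundamental groups. For $n>0$, by induction and pullback, we may assume that $\tau_{\le n}Z$ is small. Then $\pi_{n+1}Z$ is the filtered union of its finitely generated submodules, which are nilpotent, and the $k$-invariant comes from one of them. This writes $Z$ as a filtered colimit of small spaces, and the map factors through one of these. The same argument applies to Lie algebras.

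Thus the truncated ind-nilpotent objects form the ind-completions of the categories of small objects. Extending rationalization by filtered colimits gives a natural map $Z\to Z_\QQ$ which rationalizes homotopy groups. It is therefore a localization onto the rational objects. The rationalizations of small spaces are compact among the rational objects and generate them under filtered colimits. So the classical equivalence extends to the ind-completions. We obtain the untruncated statement, with its natural identifications, by passing to the limit over $n$.

Finally, the power maps of $\Om Z_\QQ$ are equivalences, so there is a natural map
\[
\tag{*}
\operatorname{colim}\big(\Om Z\xrightarrow{\ 2\ }\Om Z\xrightarrow{\ 3\ }\cdots\big)\to\Om Z_\QQ.
\]
It is bijective on components by segment \ref{malcev}. On the higher homotopy groups of the component of $g$, the $m$th power map acts by $1+g+\dots+g^{m-1}$. These groups are unions of nilpotent $g$-modules. By d\'evissage to trivial modules, the colimit is their rationalization. So (*) is an equivalence.
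\end{proof}

\segment{indproof}{Proof of theorem \ref{indthm}}
The functor $X\mapsto X^\circ$ identifies pointed connected sheaves with those presheaves of pointed connected spaces whose loop space is a sheaf; both are equivalent to group objects in sheaves. Likewise, $L\mapsto L^\circ$ identifies connective sheaves of Lie algebras with those presheaves of connective Lie algebras whose underlying space is a sheaf.

Apply proposition \ref{classical} to presheaves. Since $\Om B\simeq\Om^\infty$, the two sheaf conditions correspond. By \ref{classical}(*), rationalization preserves the sheaf condition. It rationalizes homotopy sheaves, so $X\to X_\QQ$ is an equivalence exactly when $X$ is rational. This proves the theorem for sheaves which are not required to be $\Af^1$-invariant.

The homotopy sheaves of $BL$ are $\exp H_0L$ and the $H_iL$ for $i\ge1$. The groups of sections of $\pi_1$ of an ind-nilpotent sheaf are locally nilpotent, since finitely many sections lift to loops on some cover. So by \ref{morel}(1), \ref{morel}(3) and proposition \ref{explog}, $BL$ is motivic if and only if $L$ lies in $D(\QQ)$. By the same results, $X_\QQ$ is motivic whenever $X$ is.

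The localization from presheaves of complexes to $D(\QQ)$ is symmetric monoidal and preserves colimits. Hence Lie algebras in $D(\QQ)$ are the same as sheaves of Lie algebras whose underlying complex lies in $D(\QQ)$. The statements about chains follow by applying this localization to their sectionwise versions. \qed

\section{Main theorem}

\segment{ov4}{Overview}
Three things separate theorem \ref{indthm} from theorem \ref{main}. We must match the two notions of positive weight, show that each of them implies ind-nilpotence, and identify $D(\QQ)(1)$ with a category of motives.

The first step uses only formal properties of birational localization, for which see also \cite{ABH,Ma}. A presheaf which takes disjoint unions to products and inverts dense open immersions automatically satisfies Nisnevich excision. So birational motivic spaces are closed under sifted colimits of presheaves. They are also closed under internal mapping objects, so $\Lb$ preserves finite products.

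\begin{sprop}\label{pw}
\begin{enumerate}
\item A pointed connected motivic space $X$ has positive weight if and only if $\Om X$ does.
\item A connective $L\in D(\QQ)$ lies in $D(\QQ)(1)$ if and only if $\Om^\infty L$ has positive weight.
\item A smooth $\Af^1$-connected variety has positive weight.
\end{enumerate}
\end{sprop}

\begin{proof}
(1) The space $X$ is the bar construction on $\Om X$. So $\Lb X$ is the sectionwise bar construction on the group object $\Lb\Om X$.

(2) A connective complex is a product preserving functor from the opposite of the category of finite dimensional vector spaces to spaces. As $\Lb$ preserves products, it also computes the birational localization of connective complexes. Hence $\Om^\infty L$ has positive weight if and only if $L$ is left orthogonal to the birational objects of $D(\QQ)$. By segment \ref{conv}, this means that $L\in D(\QQ)(1)$.

(3) Such a variety $X$ has a rational point. By the proof of (1), all spaces of sections of $\Lb X$ are connected. The unit $X\to\Lb X$ is a section over $X$, so it is null. Hence the identity of $\Lb X$ is null.
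\end{proof}

\begin{sprop}\label{auto}
Every $X\in\Spc^+$ is ind-nilpotent. So is every connective Lie algebra $L$ in $D(\QQ)$ whose underlying complex lies in $D(\QQ)(1)$.
\end{sprop}

We prove this in segments \ref{auto1}--\ref{auto3}. Put $G=\pi_1X$ and $\Ga=G_{-1}$. By proposition \ref{pw}(1), every map from $G$ to a birational $\Af^1$-invariant sheaf of sets is constant. The same holds for $G_K$, since base change preserves birational equivalences.

\segment{auto1}{}
We first show that an element $g\in G(K)$ which acts trivially on $\Ga_K$ is central in $G(K)$.

For $W$ smooth over $K$, let $S(W)\subset G(W)$ consist of the sections which extend to a smooth compactification. A rational map from a smooth variety to a proper one is defined outside codimension $2$, and $G$ is unramified. So $S(W)$ does not depend on the compactification, and $S$ is a birational $\Af^1$-invariant subsheaf of $G_K$.

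Consider the map $f:G_K\to G_K$ given by $f(h)=h^{-1}gh$. Let $h\in G(W)$, and henselize a smooth compactification of $W$ at the generic point of a boundary divisor. There we have $h=\phi(\varpi)u$ by (G2). Since $g$ commutes with $\phi$, we get $f(h)=f(u)$, which extends over the divisor. Thus $f$ takes values in $S$. So $f$ is constant, and $g$ is central.

\segment{auto2}{}
Let $U$ be connected with function field $K$, and let $N\subset G(U)\subset G(K)$ be a finitely generated subgroup. By corollaries \ref{gamma} and \ref{act}(2), it acts nilpotently on $Z_K$ and on $(\Ga/Z)_K$. So each group of sections of $\Ga_K$ has a series of normal subgroups, of length at most some fixed $c$, on whose factors $N$ acts trivially. By Kaloujnine's theorem, the $c$th term of the lower central series of $N$ acts trivially on $\Ga_K$. By segment \ref{auto1}, that term is central. Hence $N$ is nilpotent.

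\segment{auto3}{}
By corollary \ref{act}(2), the group $N$ also acts nilpotently on $\pi_iX|_U$ for each $i\ge2$, and hence on the cohomology of this sheaf. The Postnikov tower of $X$ gives $\pi_i(X(U))$ a finite filtration by subquotients of the groups
\[
H^j(U,\pi_{i+j}X),\qquad0\le j\le\dim U,
\]
on which $\pi_1(X(U))$ acts through $G(U)$. It follows that every finitely generated subgroup of $\pi_1(X(U))$ is nilpotent and acts nilpotently on the higher homotopy groups. So $X$ is ind-nilpotent.

As for $L$, the sections of $H_0L$ are $\otimes$-nilpotent by proposition \ref{smash}. Iterated brackets factor through maps $H_0((H_0L)^{\otimes n}\otimes H_iL)\to H_iL$. So finitely many sections of $H_0L$ over $U$ act nilpotently on $H_iL|_U$ for each $i\ge0$. The same filtration shows that $L^\circ(U)$ is ind-nilpotent. This finishes the proof of proposition \ref{auto}.

\begin{sprop}\label{descent}
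Every $E\in D(\QQ)(1)$ satisfies \'etale descent.
\end{sprop}

The proof occupies segments \ref{d1}--\ref{d3}. It uses the geometric transfer of Morel \cite{Mo} and Levine \cite{Le2}. For related results with integral coefficients and higher twists, see \cite{BY,Ba}.

\segment{d1}{}
Let $K'/K$ be a Galois extension with group $\Pi$. Working over $K$ with $\QQ$-coefficients, let $p:T\otimes C(K')\to T$ be the projection. We claim that it induces an equivalence
\[
\tag{*}
(T\otimes C(K'))_\Pi\simeq T.
\]
Note that $\End(T)=GW(K)\otimes\QQ=\QQ$, and similarly over $K'$. Realize $\Spec K'$ as a closed point $x$ of $\Af^1_K$. The collapse map $\PP^1\to\PP^1/(\PP^1\setminus x)$ gives a morphism
\[
\tau:T\to T\otimes C(K').
\]
Over $K'$ it becomes a map $T\to\bigoplus_\Pi T$. Each component is a form of rank one, so is equal to $1\in\QQ$. Hence $p\tau=[K':K]$. By adjunction, maps $T\otimes C(K')\to T\otimes C(K')$ correspond to maps $T\to\bigoplus_\Pi T$ over $K'$. Both $\tau p$ and $\sum_{\sigma\in\Pi}\sigma$ correspond to $(1,\dots,1)$, so they are equal. This proves (*).

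\segment{d2}{}
Let $Y$ be the cone of the map $E_K\to E(-\otimes_KK')^\Pi$ of sheaves over $K$. By \ref{d1}(*), the internal Hom from $T$ to $Y$ vanishes, so $Y$ is birational. Therefore $Y(\Dh^n_K)\simeq Y(\Delta^n_K)\simeq Y(K)$ for all $n$, and
\[
Y(K)\simeq\operatorname{cone}\Big(|E(\Dh^\bullet_K)|\to|E(\Dh^\bullet_{K'})|^\Pi\Big).
\]
Both terms vanish by \ref{levine}(*). Thus $E(K)\simeq E(K')^\Pi$.

\segment{d3}{}
Let $W\to U$ be a finite \'etale Galois cover with group $\Pi$. Filter both sides of $E(U)\to E(W)^\Pi$ by codimension of support in $U$. By homotopy purity, a point $x$ of codimension $c$ contributes to the graded pieces a shift of the map
\[
E'(x)\to E'(W_x)^\Pi,\qquad E'=\underline{\operatorname{Hom}}(T^{\otimes c},E).
\]
This is an equivalence for $c=0$ by segment \ref{d2}, and for $c>0$ by \ref{d1}(*). So $E(U)\simeq E(W)^\Pi$. A Nisnevich sheaf of $\QQ$-complexes with this property satisfies \'etale descent \cite[Theorem 3.3.23]{CD}. This proves proposition \ref{descent}.

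\segment{mainproof}{Proof of theorem \ref{main}}
By a theorem of Ayoub \cite[Appendix B]{Ay}, adding transfers identifies the \'etale localization of $D(\QQ)$ with $\DM^\eff(k,\QQ)$, as symmetric monoidal categories. By proposition \ref{descent}, the localization functor is fully faithful on $D(\QQ)(1)$. It preserves colimits and takes $T\otimes C(U)$ to $M(U)(1)[1]$. So $\Lie(\DM^+)$ is the category of connective Lie algebras in $D(\QQ)$ whose underlying complex lies in $D(\QQ)(1)$.

By proposition \ref{auto}, these Lie algebras and the objects of $\Spc^+$ are all ind-nilpotent. Since $\Om BL\simeq\Om^\infty L$, proposition \ref{pw} shows that the equivalence of theorem \ref{indthm} restricts to an equivalence between $\Lie(\DM^+)$ and the rational objects of $\Spc^+$. This is (1).

If $X\in\Spc^+$, then $\Om X_\QQ$ is a filtered colimit of copies of $\Om X$, so $X_\QQ\in\Spc^+$. Define $\la X$ by $B\la X=X_\QQ$. The universal property of $X_\QQ$ makes $\la$ left adjoint to $B$. Properties (2) and (3) are now contained in segment \ref{auto2} and theorem \ref{indthm}. \qed

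\section{Suspensions and the case of rational surfaces}

\segment{susp}{}
The category $\Spc^+$ is closed under colimits of pointed motivic spaces, and $\la$ preserves colimits. Let $A$ be a pointed motivic space of positive weight, not necessarily connected. Its reduced motive $\widetilde M(A)$ lies in $\DM^+$, and for $L\in\Lie(\DM^+)$ we have
\[
\Map_*(\Sigma A,BL)=\Map_*(A,\Om^\infty L)=\Map(\widetilde M(A),L).
\]
Hence the model of a suspension is a free Lie algebra:
\[
\tag{*}
\la(\Sigma A)\simeq\Free(\widetilde M(A)).
\]

\segment{phi}{}
The symmetry of $\QQ(1)\otimes\QQ(1)$ is the identity, and the space of endomorphisms of $\QQ(n)$ is discrete. So there is a symmetric monoidal functor $\Phi$, preserving colimits, from complexes of vector spaces with an additional nonnegative weight grading to $\DM^\eff(k,\QQ)$. It takes $\QQ$ in weight $n$ to $\QQ(n)$.

Let $\ff=\bigoplus\ff_n$ be the free graded Lie algebra on generators $x_1,\dots,x_r$ of degree $1$ and weight $1$. As $\PP^1\simeq\Sigma\Gm$, formula \ref{susp}(*) gives
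\[
\tag{*}
\la\Big(\bigvee^r\PP^1\Big)\simeq\Phi(\ff)=\bigoplus_{n\ge1}\ff_n\otimes\QQ(n)[n].
\]
In particular,
\[
\pi_i\Big(\bigvee^r\PP^1\Big)\otimes\QQ\cong\bigoplus_{n\ge1}\ff_n\otimes\Hh^{n+1-i}(\QQ(n)).
\]

\begin{sthm}[Rational surfaces]\label{surf}
Suppose that $k$ is algebraically closed. Let $X$ be a smooth projective rational surface of Picard number $r\ge2$, with intersection matrix $(b_{ij})$. Let $\fg$ be the quotient of $\ff$ by the ideal generated by $\omega=\sum b_{ij}[x_i,x_j]$. Then $\la X\simeq\Phi(\fg)$. Consequently,
\[
\pi_i(X)\otimes\QQ\cong\bigoplus_{n\ge1}\fg_n\otimes\Hh^{n+1-i}(\QQ(n)),
\]
and $\dim\fg_n$ is the number $\ell_n$ of segment \ref{overview}.
\end{sthm}

We prove this in segments \ref{s1}--\ref{s3}.

\segment{s1}{}
By Asok--Morel \cite[Theorem 3.2.1]{AM}, $X$ is $\Af^1$-equivalent either to $\PP^1\times\PP^1$ or to the blow-up of $\PP^2$ in a fixed set of $r-1$ points. There are toric surfaces of every Picard number, and for $r=2$ both of these models are toric. So we may assume that $X$ is toric.

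Let $z$ be a fixed point of the torus. The $r+1$ standard charts which do not contain $z$ cover $X\setminus z$. Take them in cyclic order. Each is an affine plane. Each after the first meets the union of its predecessors in a copy of $\Af^1\times\Gm$, which lies inside the previous chart. Hence $X\setminus z\simeq\bigvee^r\PP^1$. The chart around $z$ exhibits $X$ as the cofiber of a map
\[
\Sigma\Gm^{\wedge2}\simeq\Af^2\setminus0\to\bigvee^r\PP^1.
\]
By \ref{susp}(*), $\la X$ is obtained from $\Phi(\ff)$ by attaching one cell, along a map $w:\QQ(2)[2]\to\Phi(\ff)$.

\segment{s2}{}
Let $K_*=K^M_*(k)\otimes\QQ$, and give $K_j$ degree $-j$. We have
\[
\operatorname{Hom}(\QQ(a)[a],\QQ(n)[n])=K_{n-a}
\]
by \cite{MVW}, and $\QQ(a)$ is compact. So maps $\QQ(a)[a]\to\Phi(\ff)$ are the elements of degree $a$ in $K_*\otimes\ff$. Endomorphisms of the free Lie algebra $\Phi(\ff)$ correspond to $K_*$-linear substitutions for the $x_i$.

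Write $w=w_2+w_3+\cdots$, a finite sum with $w_n\in K_{n-2}\otimes\ff_n$. As for any cell attachment, the quadratic part $w_2$ gives the reduced diagonal of the new cell in the Chevalley--Eilenberg coalgebra. By theorem \ref{main}(3), this is the intersection form of $X$. After a linear change of the $x_i$ and a rescaling of the cell, we may therefore assume $w_2=\omega$.

Let $J\subset K_*$ be the ideal generated by the coefficients of $w-\omega$. It is contained in an ideal generated by finitely many elements of $K_1$. These anticommute and have square zero, so $J$ is nilpotent.

Suppose that $w\equiv\omega$ modulo $J^m$, with $m\ge1$. A substitution $x_i\mapsto x_i+y_i$, with $y_i\in J^m\otimes\ff$ of degree $1$, is an automorphism. Modulo $J^{m+1}$, it adds
\[
2\sum b_{ij}[y_i,x_j]
\]
to $w$. The matrix $(b_{ij})$ is invertible, and $\ff_n=[\ff_{n-1},\ff_1]$. So we can choose the $y_i$ to make $w\equiv\omega$ modulo $J^{m+1}$. After finitely many steps, $w=\omega$.

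\segment{s3}{}
Thus $\la X$ is the image under $\Phi$ of the differential graded Lie algebra obtained from $\ff$ by freely adjoining an element with boundary $\omega$. This is the Quillen model of a simply connected $4$-manifold with intersection form $(b_{ij})$. For $r\ge2$, the top cell of such a manifold is inert \cite{HL}. This means that the model is quasi-isomorphic to its quotient $\fg$, and that the enveloping algebra of $\fg$ has Hilbert series $1/(1-rt+t^2)$. The Poincar\'e--Birkhoff--Witt theorem gives $\dim\fg_n=\ell_n$. Taking homology sheaves of $\Phi(\fg)$ and applying theorem \ref{main}(2) finishes the proof of theorem \ref{surf}.

\segment{nonnil}{Remark}
In theorem \ref{surf}, the Malcev Lie algebra of $\pi_1X$ is
\[
\bigoplus_{n\ge1}\fg_n\otimes K_n^M,
\]
with the bracket of $\fg$ and the product of Milnor K-theory. For $r\ge3$ every $\fg_n$ is nonzero, and over $k=\CC$ so is every $K^M_n(\CC)\otimes\QQ$. Since $\fg$ and Milnor K-theory are generated in degree one, even the stalk $\pi_1(X)(\CC)$ fails to be nilpotent, although all its finitely generated subgroups are nilpotent.

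\end{document}
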